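\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\Cal}{\mathcal}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Explicit deviation exponents for rational billiards]
{Explicit deviation exponents and exceptional directions for rational polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every translation surface of genus $g\ge 2$ with $\sigma$ cone points, ergodic integrals in almost all directions deviate from their mean by $O(T^{1-\alpha})$, where $\alpha=c\,(g\sigma)^{-3/2}(\log g)^{-3}$ and $c$ is an absolute constant. Some power saving holds in all directions outside a set of Hausdorff dimension at most $1/2$, and this bound on the dimension is optimal. Both results apply to billiards in rational polygons.
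\end{abstract}
\maketitle

\section{Introduction and Main Results}

S.~Kerckhoff, H.~Masur and J.~Smillie \cite{KMS} showed that on every translation surface almost all directional flows are uniquely ergodic. J.~Athreya and G.~Forni \cite{AF} added a rate: in almost all directions, ergodic integrals of weakly differentiable functions deviate from their mean by $O(T^{1-\alpha})$, where $\alpha>0$ depends only on the stratum. Their exponent comes from a compactness argument, and their exceptional set is only shown to be null. In this paper we give an explicit exponent and the optimal bound for the dimension of the exceptional set.

Both questions have been studied since. By the work of A.~Zorich \cite{Zorich} and Forni \cite{Forni}, deviations are governed by the second Lyapunov exponent $\lambda_2$ of the Kontsevich-Zorich cocycle. J.~Chaika and A.~Eskin \cite{CE}, building on \cite{EM} and \cite{EMM}, proved that every surface has, in almost all directions, the exponents of an $SL(2,\R)$-invariant measure. The first question thus asks for a lower bound on $1-\lambda_2$ valid for \emph{all} such measures on a stratum. The value of $\lambda_2$ is known in genus two \cite{Bainbridge} and in special families \cite{BM}, and there is a formula for the sum of the exponents \cite{EKZ}. We know of no published general bound with polynomial dependence on the genus.

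On the second question, the authors of \cite{AAEKMU} observed that their large deviation theorem gives dimension less than $1$ for the exceptional set of \cite{AF}. The bound $1/2$ was known for non-uniquely ergodic directions \cite{Masur} and for directions which diverge on average \cite{AAEKMU}.

\subsection{Holomorphic differentials and strata}
Let $S$ be a closed surface of genus $g\ge2$ and let $\Omega$ be a stratum of unit-area holomorphic differentials on $S$. We write $\Sigma$ for the set of zeros of $\omega\in\Omega$ and $\sigma=\#\Sigma$, so that $1\le\sigma\le2g-2$. The group $SL(2,\R)$ acts on $\Omega$ through the flat charts. We put
$$
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
$$
Let $\varphi_{\theta,t}$ be the vertical flow of $r_\theta\omega$. Integrals over $S$ are taken with respect to the flat area.

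\subsection{Main Theorems}
We say that a direction $\theta\in\Sone$ has \emph{power saving $\alpha$} on $\omega$ if there is $K=K_\omega(\theta)$ such that
\begin{equation}\label{eq:saving}
\left|\int_0^Tf(\varphi_{\theta,t}(x))\,dt-T\int_Sf\right|\le K\,\|f\|_{H^1(S)}\,T^{1-\alpha}
\end{equation}
for all $f\in H^1(S)$, all $T\ge1$ and all $x$ with non-singular forward orbit.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, for every stratum $\Omega$ of genus $g\ge 2$ with $\sigma$ zeros and every $\omega\in\Omega$, almost all directions have power saving
$$
\alpha(\Omega)=\frac{c}{(g\sigma)^{3/2}(\log g)^3}\,.
$$
\end{theorem}

\begin{theorem}\label{dimension}
For every stratum $\Omega$ and every $\epsilon>0$ there is $\alpha>0$ such that, for all $\omega\in\Omega$, the directions without power saving $\alpha$ form a set of Hausdorff dimension at most $1/2+\epsilon$. Hence the directions with no positive power saving form a set of Hausdorff dimension at most $1/2$.
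\end{theorem}

Applying \eqref{eq:saving} to the components of closed $1$-forms supported away from $\Sigma$ gives the same statements for the deviation in homology, as in \cite[Theorem 1.2]{AF}. Theorem \ref{main} is derived from the following estimate, which occupies most of the paper.

\begin{theorem}[Spectral gap]\label{gap}
There is an absolute constant $c>0$ such that every ergodic $SL(2,\R)$-invariant probability measure $\mu$ on $\Omega$ satisfies
$$
1-\lambda_2^\mu\ge c\,(g\sigma)^{-3/2}(\log g)^{-3}.
$$
\end{theorem}

The number $1/2$ in Theorem \ref{dimension} is optimal, because non-ergodic directions have no power saving. They have dimension $1/2$ in the examples of Y.~Cheung \cite{Cheung}; for typical surfaces see \cite{AC} and the recent preprint \cite{typical}.

We do not obtain the optimal power of $g$ in Theorem \ref{gap}. The double regular $(2g+1)$-gon has $\sigma=1$ and $1-\lambda_2=2/(2g-1)$ \cite{BM}. Thus, for a bounded number of zeros, the best power lies between $1$ and $3/2$. We expect it to be $1$, but we have not proved this.

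\subsection{Rational Polygonal Billiards}
Let $P$ be a simply connected $k$-gon with angles $\pi p_i/q_i\in(0,2\pi)$ in lowest terms, and let $N$ be the least common multiple of the $q_i$. The unfolding of $P$ has genus at most $kN/2$, and it has
$$
\sigma(P)=\sum_{i:\ p_i>1}N/q_i
$$
cone points (see \cite{MT}). We leave aside the classical case $\sigma(P)=0$, where the unfolding is a torus.

\begin{corollary}
The billiard flow in $P$, restricted to the invariant surface of direction $\theta$, satisfies \eqref{eq:saving} with
$$
\alpha=c\,\bigl(kN\sigma(P)\bigr)^{-3/2}(\log kN)^{-3}
$$
for almost all $\theta$. It satisfies \eqref{eq:saving} with some $\alpha>0$ for all $\theta$ outside a set of Hausdorff dimension at most $1/2$.
\end{corollary}

We have $\sigma(P)\le k$ when $N$ is prime, and $\sigma(P)\le4$ for all right and all isosceles triangles. In these cases, for fixed $k$, the exponent is $N^{-3/2-o(1)}$. The regular polygons mentioned above come from right triangles, and their spectral gap has order $N^{-1}$.

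\medskip
The paper is organized as follows. Section \ref{prelim} fixes notation and states the results we quote. In section \ref{penalized} we attach to a set $A\subset S$ a bounded subharmonic function on the Teichm\"uller disc. It increases by a definite amount whenever $A$ is close to a union of small flat discs and has enough capacity. In section \ref{geometry} we show that, on a typical surface, the capacity condition is governed by the number of zeros rather than by the genus. In section \ref{spectral} we show that a small spectral gap yields a set which stays close to a union of discs for a long time, and we prove Theorem \ref{gap}. Theorems \ref{main} and \ref{dimension} are proved in section \ref{proofs}.

Several of our tools have well-known origins. Lemma \ref{lm:average} is a form of the plurisubharmonicity of energy \cite{Toledo}. Its proof applies the Fourier method of \cite{GK} to the Cauchy-Riemann operators of \cite{Forni97}; compare also the recent work on irrational triangles \cite{OAI}. The variational problem of section \ref{penalized} is a smoothed Hele-Shaw problem, and Lemma \ref{lm:third} is a version of Hadamard's variational formula (see \cite{GV}). The use of Voronoi cells goes back to \cite{MS}, and that of drift inequalities on strata to \cite{EMa} and \cite{Athreya}. The covering argument for Theorem \ref{dimension} follows \cite{KKLM} and \cite{AAEKMU}.

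\section{Preliminaries}\label{prelim}

In sections \ref{prelim}--\ref{spectral}, the letters $c$ and $C$ denote positive absolute constants, which may change from line to line. In particular they do not depend on the genus.

\subsection{Flat discs}
We regard all the surfaces $G\omega$, $G\in SL(2,\R)$, as flat structures on the same set $S$. They have the same area measure $|\cdot|$, the same $L^2$ norm $\|\cdot\|$ and the same space $H^1(S)$. Let $X,Y$ be the horizontal and vertical unit vector fields of $\omega$, and let
$$
\Delta=X^2+Y^2,\qquad D_\omega(u)=\|Xu\|^2+\|Yu\|^2 .
$$
Let $d(x)$ be the flat distance from $x$ to $\Sigma$. The cone angles add up to at most $8\pi g$, so
\begin{equation}\label{eq:nbhd}
|\{d\le\rho\}|\le4\pi g\rho^2 .
\end{equation}
For $\rho\le d(x)$, the disc $B(x,\rho)$ is the immersion $y\mapsto x+y$ of $\{y\in\R^2:|y|<\rho\}$. Integrals, means $\langle\cdot\rangle_B$, proportions and medians on a disc are always computed in the variable $y$. We put $B_x=B(x,d(x)/2)$.

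The involution $(x,y)\mapsto(x+y,-y)$ preserves measure on $S\times\R^2$, and $|d(x+y)-d(x)|\le|y|$. It follows that, for $\psi\ge0$,
\begin{equation}\label{eq:transport}
\int_{\{d>\rho\}}\langle\psi\rangle_{B(x,\rho)}\le\int_S\psi\,,\qquad
\frac14\int_S\psi\le\int_S\langle\psi\rangle_{B_x}\le9\int_S\psi\,.
\end{equation}

\subsection{The Kontsevich-Zorich cocycle}
The Hodge norm $\|\zeta\|_\omega$ of $\zeta\in H^1(S,\R)$ is the $L^2$ norm of its harmonic representative $\xi_1\,dx+\xi_2\,dy$. The functions $\xi_1,\xi_2$ are harmonic on $S\setminus\Sigma$. They have zero mean exactly when $\zeta$ lies in the symplectic complement $I^\perp$ of the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. Let
$$
\Phi_{s,t}(\omega)=\max\bigl\{\|\zeta\|_{g_t\omega}:\ \zeta\in I^\perp,\ \|\zeta\|_{g_s\omega}=1\bigr\}\le e^{|t-s|}.
$$
The exponent $\lambda_2^\mu$ is the $\mu$-almost sure limit of $t^{-1}\log\Phi_{0,t}$. We use the following results. Here and below $d\theta$ has total mass one.

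\begin{theorem}[{Forni \cite{Forni}; \cite[Lemma 4.2]{AF}}]\label{th:Forni}
There is a continuous function $\Lambda:\Omega\to[0,1)$ such that $\log\Phi_{s,t}(\omega)\le\int_s^t\Lambda(g_v\omega)\,dv$ for $s\le t$. In particular $\lambda_2^\mu<1$.
\end{theorem}

\begin{theorem}[Chaika and Eskin \cite{CE}]\label{th:CE}
For every $\omega\in\Omega$ there is an ergodic $SL(2,\R)$-invariant probability measure $\mu$ such that, for almost all $\theta$, the ray $\{g_tr_\theta\omega\}_{t\ge0}$ equidistributes for $\mu$ and $t^{-1}\log\Phi_{0,t}(r_\theta\omega)\to\lambda_2^\mu$.
\end{theorem}

\begin{theorem}[{Eskin and Masur \cite{EMa}; Athreya \cite[Lemma 2.10]{Athreya}}]\label{th:height}
For every $\epsilon\in(0,1)$ there are a proper continuous function $V:\Omega\to[1,\infty)$ and a constant $b$ with the following properties. The ratio $V(G\omega)/V(\omega)$ is bounded, uniformly in $\omega$, for $G$ in any compact set. For every large $t$ there is $b_t$ such that, for all $\omega\in\Omega$,
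$$
\int V(g_tr_\theta\omega)\,d\theta\le b\,e^{-(1-\epsilon)t}V(\omega)+b_t\,.
$$
\end{theorem}

\subsection{A random walk}
Put $\omega^\theta=g_1r_\theta\omega$ and $\Cal PV(\omega)=\int V(\omega^\theta)\,d\theta$. The associated random walk is $\omega_{k+1}=g_1r_{\theta_k}\omega_k$, where the angles $\theta_k$ are independent and uniform. Every $SL(2,\R)$-invariant probability measure $\mu$ is stationary for it. For a finite function $V\ge0$ and $\chi<1$,
\begin{equation}\label{eq:drift}
\Cal PV\le\chi V+b\quad\Longrightarrow\quad
\Cal P^kV\le\chi^kV+\frac b{1-\chi}\ \text{ and }\ \int V\,d\mu\le\frac b{1-\chi}\,.
\end{equation}
For the last bound, integrate $\Cal P^k\min(V,N)$, then let $k$ and afterwards $N$ tend to infinity.

\section{A penalized Dirichlet problem}\label{penalized}

\subsection{The problem}
By Harnack's inequality there is an absolute $C_0\ge1$ with the following property. If $H\ge0$ on the unit disc and $|\Delta'H|\le4$, where $\Delta'$ is the Laplacian of $\omega$ or of some $\omega^\theta$ written in a flat chart of $\omega$, then
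\begin{equation}\label{eq:Harnack}
\sup_{B'}H\le C_0\bigl(\inf_{B'}H+1\bigr),\qquad B'=\{|y|<1/2\}.
\end{equation}

Fix a Borel set $A\subset S$ of area $a\in(0,1/2]$ and a radius $r>0$. Let $F$ be the indicator function of $A$. Let $w=1$ on $A$ and $w=4$ elsewhere. Put
$$
\kappa=2C_0r^2,\qquad\Psi(s)=|s|-\kappa\bigl(1-e^{-|s|/\kappa}\bigr).
$$
For $\tau\ge0$ define
$$
J_\omega(\tau)=\min_{u\in H^1(S)}\Bigl\{\frac12D_\omega(u)+\int_Sw\,\Psi(u-\tau F)\Bigr\}.
$$
The functional is strictly convex and coercive, so it has a unique minimizer $u_\tau$. Truncation shows that $0\le u_\tau\le\tau$, and the test function $u=0$ gives
\begin{equation}\label{eq:Jbound}
0\le\tfrac12D_\omega(u_\tau)\le J_\omega(\tau)\le a\tau .
\end{equation}
Let $h_\tau=|u_\tau-\tau F|$, so that $h_\tau=\tau-u_\tau$ on $A$ and $h_\tau=u_\tau$ elsewhere. The Euler-Lagrange equation is
\begin{equation}\label{eq:EL}
\Delta u_\tau=w\,\Psi'(u_\tau-\tau F)=
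\begin{cases}-(1-e^{-h_\tau/\kappa})&\text{on }A,\\ 4(1-e^{-h_\tau/\kappa})&\text{on }S\setminus A.\end{cases}
\end{equation}
In particular $|\Delta u_\tau|\le4$ and $u_\tau$ is continuous.

We call $x\in A$ \emph{$r$-interior} for $\omega$ if $d(x)>r$ and the proportion of $B(x,r)$ outside $A$ is at most $\eta_0$. The small absolute constant $\eta_0$ is fixed in the proof of Lemma \ref{lm:gain}.

\subsection{Variation with the surface}
Let $\partial=X-iY$, $\bar\partial=X+iY$, $\mathsf c=\cosh1$ and $\mathsf s=\sinh1$.

\begin{lemma}\label{lm:average}
Let $u^\theta=\sum_{k\in\Z}v_ke^{2ik\theta}$ be a continuous $\pi$-periodic family of real functions in $H^1(S)$. Then
$$
\int D_{\omega^\theta}(u^\theta)\,d\theta\ge D_\omega(v_0)+\|\mathsf s\,\partial v_0-\mathsf c\,\bar\partial v_1\|^2 .
$$
\end{lemma}

\begin{proof}
For real $u$ we have $D_{\omega^\theta}(u)=\|\mathsf c\,\partial u-\mathsf s\,e^{-2i\theta}\bar\partial u\|^2$. By Parseval's identity the left side equals $\sum_k\|\mathsf c\,\partial v_k-\mathsf s\,\bar\partial v_{k+1}\|^2$. Discard the terms with $k<0$. For $k\ge0$ use
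$$
\|\mathsf c\,\partial v_k-\mathsf s\,\bar\partial v_{k+1}\|^2
=\|\mathsf s\,\partial v_k-\mathsf c\,\bar\partial v_{k+1}\|^2+\|\partial v_k\|^2-\|\bar\partial v_{k+1}\|^2 .
$$
Every complex $v\in H^1(S)$ satisfies $\|\partial v\|=\|\bar\partial v\|$, because $\int_Sdv\wedge d\bar v=0$. So the last two terms telescope to $\|\partial v_0\|^2=D_\omega(v_0)$.
\end{proof}

\begin{lemma}\label{lm:gain}
Let $E_\tau$ be the set of $r$-interior points $x$ with $\kappa\le h_\tau(x)\le2\kappa$. Then
$$
\int J_{\omega^\theta}(\tau)\,d\theta\ge J_\omega(\tau)+c\,r^2|E_\tau| .
$$
\end{lemma}

\begin{proof}
Let $u$ and $u^\theta$ be the minimizers for $\omega$ and $\omega^\theta$. By strict convexity $u^\theta$ depends continuously on $\theta$. Define $v_k$ as in Lemma \ref{lm:average}, and put $\nu=\mathsf s\,\partial v_0-\mathsf c\,\bar\partial v_1$ and
$$
\beta^\theta=\Psi(u^\theta-\tau F)-\Psi(u-\tau F)-\Psi'(u-\tau F)(u^\theta-u)\ge0 .
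$$
Lemma \ref{lm:average} and equation \eqref{eq:EL}, tested against $v_0-u$, give
$$
\int J_{\omega^\theta}(\tau)\,d\theta-J_\omega(\tau)\ge\int_S\Cal E,\qquad
\Cal E=\tfrac12|\nu|^2+\tfrac12|\nabla(v_0-u)|^2+\int\beta^\theta\,d\theta .
$$
By \eqref{eq:transport} it suffices to show that $\langle\Cal E\rangle_{B(x,r)}\ge cr^2$ for $x\in E_\tau$.

Divide lengths by $r$, and divide $u$, $u^\theta$, $\tau$, $\kappa$ and $\Cal E$ by $r^2$. We may then assume that $r=1$ and $\kappa=2C_0$. We must bound $I=\int_{B(x,1)}\Cal E$ from below.

Let $H=\tau-u$ and $H^\theta=\tau-u^\theta$. These functions are non-negative. Since $\kappa\le H(x)\le2\kappa$, inequality \eqref{eq:Harnack} gives $1\le H\le C$ on $B'$. By \eqref{eq:EL}, $\Delta H\ge2c_0:=1-e^{-1/\kappa}$ on $A\cap B'$, and $\Delta H\ge-4$ everywhere. Fix a smooth probability density $\psi$ supported in $B'$. If $\eta_0$ is small, then $\int\psi\,\Delta H\ge c_0$.

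On the other hand, $\mathsf s\,\Delta v_0=\bar\partial\nu+\mathsf c\,\bar\partial^2v_1$ as distributions, and $|v_1|\le\int|H^\theta-H|\,d\theta$. Integrating by parts, we get
\begin{equation}\label{eq:local}
\begin{split}
c_0&\le C\int_{B'}\bigl(|\nabla(v_0-u)|+|\nu|+|v_1|\bigr)\\
&\le C\sqrt I+C\int\!\!\int_{B'}|H^\theta-H|\,d\theta .
\end{split}
\end{equation}
Since $H\le C$ on $B'$, we have $\beta^\theta\ge c\min(|H^\theta-H|,|H^\theta-H|^2)$ on $A\cap B'$. So $N^\theta=\int_{A\cap B'}|H^\theta-H|$ satisfies $\int N^\theta d\theta\le C(I+\sqrt I)$.

It remains to treat $B'\setminus A$. We have $\inf_{B'}H^\theta\le C(1+N^\theta)$, and by \eqref{eq:Harnack} the same bound holds for $\sup_{B'}H^\theta$. Hence $\int_{B'\setminus A}|H^\theta-H|\le C\eta_0(1+N^\theta)$. Now \eqref{eq:local} yields $c_0\le C(I+\sqrt I+\eta_0)$. For small $\eta_0$ this gives $I\ge c$.
\end{proof}

\subsection{Variation with the parameter}
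The next lemma shows that, as $\tau$ increases, points cannot pass quickly through the sets $E_\tau$. A dot denotes $\partial/\partial\tau$.

\begin{lemma}\label{lm:third}
The function $h_\tau$ is smooth and non-decreasing in $\tau$, and
$$
\int_0^\infty\!\!\int_S\tau\,e^{-h_\tau/\kappa}\,\dot h_\tau^{\,3}\,d\tau\le\kappa^2a .
$$
\end{lemma}

\begin{proof}
Substitute $h_\tau=\tau-u_\tau$ on $A$ and $h_\tau=u_\tau$ elsewhere into \eqref{eq:EL}. This gives a smooth equation on the Banach space $\{u\in H^1(S):\Delta u\in L^\infty\}\subset C(S)$. Its linearization is $\Delta-W$, where $W=w\kappa^{-1}e^{-h_\tau/\kappa}$ is bounded above and away from zero. This operator is invertible, so $u_\tau$ is smooth in $\tau$ and
$$
\Delta\dot u=W(\dot u-F).
$$
By the maximum principle $0\le\dot u\le1$. Hence $\dot h=|\dot u-F|\ge0$.

Write $J=J_\omega$. We have $J'=\int_A(1-e^{-h/\kappa})\in[0,a]$, and
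$$
J''=\int_SWF(F-\dot u)=D_\omega(\dot u)+\int_SW(\dot u-F)^2\ge0 .
$$
The function $\dot u$ minimizes $v\mapsto D_\omega(v)+\int_SW(v-F)^2$. So in differentiating $J''$ only the variation of $W$ contributes:
$$
J'''=\int_S\dot W\,\dot h^2=-\kappa^{-2}\int_Sw\,e^{-h/\kappa}\,\dot h^3 .
$$
Finally, for every $\tau_1>0$,
$$
-\int_0^{\tau_1}\tau J'''(\tau)\,d\tau=J'(\tau_1)-J'(0)-\tau_1J''(\tau_1)\le a. \qedhere
$$
\end{proof}

\begin{proposition}\label{pr:Xi}
For $\tau_*>0$, let
$$
\Xi(\omega)=\frac1{a\,\tau_*^{3/2}}\int_0^{\tau_*}J_\omega(\tau)\,\tau^{-1/2}\,d\tau .
$$
Then $0\le\Xi\le1$ and $\Cal P\Xi\ge\Xi$. If the set $A'$ of $r$-interior points with $h_{\tau_*}\ge2\kappa$ has area at least $a/2$, then
$$
\Cal P\Xi(\omega)\ge\Xi(\omega)+c\,(r^2/\tau_*)^{3/2}.
$$
\end{proposition}

\begin{proof}
The first assertions follow from \eqref{eq:Jbound} and Lemma \ref{lm:gain}. Let
$$
U=\{(x,\tau)\in A'\times[0,\tau_*]:x\in E_\tau\}.
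$$
Since $h_0=0$, we have $\int_U\dot h=\kappa|A'|\ge\kappa a/2$. By H\"older's inequality and Lemma \ref{lm:third},
$$
\frac{\kappa a}2\le\Bigl(\int_U\tau\dot h^3\Bigr)^{1/3}\Bigl(\int_U\tau^{-1/2}\Bigr)^{2/3}
\le(e^2\kappa^2a)^{1/3}\Bigl(\int_U\tau^{-1/2}\Bigr)^{2/3}.
$$
Therefore $\int_0^{\tau_*}|E_\tau|\,\tau^{-1/2}d\tau\ge c\,a\sqrt\kappa\ge c\,ar$. Lemma \ref{lm:gain} concludes the proof.
\end{proof}

\section{The geometry of typical surfaces}\label{geometry}

Let $\mu$ be an $SL(2,\R)$-invariant probability measure on $\Omega$. We show that on most surfaces one can take $\tau_*$ of order $a\sigma\log^2g$ in Proposition \ref{pr:Xi}.

\subsection{Long cylinders}
Let $m_\omega(Z)$ be the modulus of a maximal open flat cylinder $Z$, that is, its height divided by its circumference. Call $Z$ \emph{long} if $m_\omega(Z)>1$. If two maximal cylinders meet, the circumference of each is at least the height of the other. So long cylinders are disjoint, and there are at most $3g-3$ of them. Put $m_\omega(x)=m_\omega(Z)$ if $x$ lies in a long cylinder $Z$, and $m_\omega(x)=0$ otherwise.

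Let $\Gamma_\omega$ be the graph whose edges are the long cylinders and whose vertices are the components of their complement. Every component contains a zero, so $\Gamma_\omega$ has at most $\sigma$ vertices.

\begin{lemma}\label{lm:cylinders}
There is an absolute constant $M\ge1$ with the following properties.
\begin{enumerate}
\item With $\mu$-probability at least $0.98$, we have $|\{m_\omega>M\}|\le1/100$, and $\Gamma_\omega$ has a spanning tree $\Cal T$ with $\sum_{Z\in\Cal T}m_\omega(Z)\le M\sigma\log g$.
\item Let $\omega_0$ have law $\mu$, and let $A$ be a random set of positive area such that $(\omega_0,A)$ is independent of the angles of the walk. Then, for $n\ge g$,
$$
\frac1n\sum_{k<n}\E\,\frac{|A\cap\{m_{\omega_k}>M\}|}{|A|}\le\frac1{100}\,.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The modulus is the area divided by the squared circumference. Hence
$$
\int m_{\omega^\theta}(Z)^\gamma d\theta=\chi(\gamma)\,m_\omega(Z)^\gamma,\qquad\chi(\gamma)=\int|g_1r_\theta e_1|^{-2\gamma}d\theta .
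$$
The function $\chi$ is strictly convex and $\chi(0)=\chi(1)=1$. So $\chi(\gamma)\le1-c(1-\gamma)$ for $1/2\le\gamma\le1$.

Call a cylinder \emph{new} if it is long for $\omega^\theta$ but not for $\omega$. New cylinders have modulus at most $e^2$ on $\omega^\theta$. Thus \eqref{eq:drift} applies, with $\chi=\chi(1/2)$, to $m_\omega(x)^{1/2}$ for fixed $x$ and to $\int_Sm_\omega^{1/2}$, both with $b=e$. It also applies to $\sum_{Z\text{ long}}m_\omega(Z)^{1/2}$, with $b=3eg$. We obtain
$$
\int\!\!\int_Sm_\omega^{1/2}\,d\mu\le C,\qquad
\E\,\frac1{|A|}\int_Am_{\omega_k}^{1/2}\le Cg\,\chi(1/2)^k+C .
$$
Markov's inequality gives (2) and the first half of (1).

Now let $\gamma=1-1/(2\log2g)$. Let $V(\omega)$ be the minimum of $\sum_{Z\in\Cal T}m_\omega(Z)^\gamma$ over spanning trees of $\Gamma_\omega$, and let $\Cal T$ attain it. The surface stays connected when we remove any family of long cylinders of $\omega$ which are not in $\Cal T$. Hence $\Gamma_{\omega^\theta}$ has a spanning tree made of cylinders of $\Cal T$ and of fewer than $\sigma$ new cylinders. This gives $\Cal PV\le\chi(\gamma)V+e^2\sigma$.

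By \eqref{eq:drift}, $V\le C\sigma\log g$ with probability at least $0.99$. On this event
$$
\sum_{Z\in\Cal T}m_\omega(Z)\le V^{1/\gamma}\le C\sigma\log g. \qedhere
$$
\end{proof}

\subsection{Voronoi cells}
Let $p\in\Sigma$ have cone angle $2\pi k_p$, and let $\vartheta\in\R/2\pi k_p\Z$ be a direction at $p$. Let $\exp\ell_p(\vartheta)$ be the largest $\rho$ such that the point at distance $\rho$ along the ray of direction $\vartheta$ satisfies $d=\rho$. In the conformal coordinates $(\vartheta,\ell)$, where $\ell=\log\rho$, the Voronoi cell of $p$ is the embedded region $\{\ell<\ell_p(\vartheta)\}$. We put $\underline\ell_p=\min_\vartheta\ell_p(\vartheta)$. Since the area is one, $\underline\ell_p\le0$.

The disc of radius $\exp\ell_p(\vartheta)$ centered at the end of the ray contains no zero, and has a second singular point on its boundary. This has two consequences:
\begin{itemize}
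\item[(a)] every saddle connection leaving $p$ within angle $\pi/3$ of $\vartheta$ has length at least $\exp\ell_p(\vartheta)$;
\item[(b)] some saddle connection leaving $p$ within angle $\pi/2$ of $\vartheta$ has length at most $2\exp\ell_p(\vartheta)$.
\end{itemize}

\begin{lemma}\label{lm:cells}
Let $L=C_1\log g$, where $C_1$ is a large absolute constant. With $\mu$-probability at least $0.99$, each function $\ell_p$ has oscillation at most $L$ on every arc of length $\pi/12$.
\end{lemma}

\begin{proof}
Write $L=2t+2$, and let $\Cal B$ be the event that the conclusion fails. It is rotation invariant. Let $\ell_*(\omega)=\min_p\underline\ell_p$, the logarithm of half the length of the shortest saddle connection.

Let $\omega\in\Cal B$. The union of the boundaries of the cells is connected, since it is a retract of $S\setminus\Sigma$. So the values of the functions $\ell_p$ together fill an interval. The directions at all the zeros are covered by $96g$ arcs of length $\pi/12$. Among these arcs, take one with oscillation greater than $L$ whose minimum $\ell_0$ is least. The values below $\ell_0$ are attained only on arcs with oscillation at most $L$, so $\ell_0\le\ell_*+96gL$.

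Choose an integer $j\in[\ell_0+t+1,\ell_0+t+2]$. Our arc contains a direction $\vartheta$ with $\ell_p(\vartheta)>j+t$. By (b), applied at the minimum of the arc, there is a saddle connection $\gamma$ of length at most $e^{j-t}$ leaving $p$ within angle $7\pi/12$ of $\vartheta$.

For a proportion $1/6$ of all rotations $r_\theta\omega$, the direction $\vartheta$ is within $\pi/12$ of a vertical direction at $p$. In that case, by (a), all saddle connections within $\pi/4$ of this vertical direction are longer than $e^{j+t}$. So $\gamma$ is within $\pi/4$ of one of the two adjacent horizontal directions. On $\omega'=g_tr_\theta\omega$, the connection $\gamma$ has length at most $e^j$ and is within $e^{-2t}$ of the horizontal. The vertical sector has opened to within $e^{-2t}$ of the two horizontal directions, and it contains no saddle connection of length at most $e^j$.

The saddle connections of length at most $e^j$ cut the circles of directions into arcs. Call a direction \emph{$j$-extreme} if it is an endpoint of such an arc of length at least $\pi/2$. For each $j$ there are at most $32g$ such directions. We have shown that $\omega'$ lies in the event $\Cal B'$ that, for some integer $j$ with $|j-\ell_*(\omega')|\le100gL$, a $j$-extreme direction is within $e^{-2t}$ of the horizontal.

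By invariance, $\mu(\Cal B)\le6\mu(\Cal B')$. Averaging over rotations gives $\mu(\Cal B')\le Cg^2Le^{-2t}$, which is small for large $C_1$.
\end{proof}

We call $\omega$ \emph{tame} if the conclusions of Lemma \ref{lm:cylinders}(1) and Lemma \ref{lm:cells} hold. Tame surfaces have $\mu$-measure at least $0.97$.

\subsection{Comparing medians}
By a median we mean the smallest one. Let $U$ be a Euclidean disc, with $R=1$, or a rectangle or flat cylinder whose two dimensions have ratio between $1/R$ and $R$. Suppose that $\{u\le s\}$ and $\{u\ge s'\}$ each occupy a proportion at least $\beta$ of $U$, where $s<s'$. The Poincar\'e inequality gives
\begin{equation}\label{eq:Poincare}
(s'-s)^2\le CR\beta^{-1}\int_U|\nabla u|^2 .
\end{equation}
We use \eqref{eq:Poincare} to compare the medians on two domains which overlap. Along a chain of $n$ domains with bounded overlap, the Cauchy-Schwarz inequality costs a further factor $n$.

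For continuous $u\in H^1(S)$, let $u[p]$ be the median of $u$, with respect to $d\vartheta\,d\ell$, on the annulus $\{\underline\ell_p-k_pL<\ell<\underline\ell_p\}$.

\begin{lemma}\label{lm:medians}
Let $\omega$ be tame, let $u\in H^1(S)$ be continuous and let $x\notin\Sigma$.
\begin{enumerate}
\item The immersion $B_x$ has multiplicity at most $2+m_\omega(x)$.
\item If $p$ is a nearest zero to $x$ and $\log d(x)\ge\underline\ell_p-C_2L$, then
$$
|\med_{B_x}u-u[p]|^2\le C'L\,(L+m_\omega(x))\,D_\omega(u),
$$
where $C'$ depends only on $C_2$.
\item For all $p,q\in\Sigma$, we have $|u[p]-u[q]|^2\le C\sigma L^2D_\omega(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that two points of $B_x$ which differ by a vector $v\neq0$ have the same image. The identity $x+y=x+y+v$ then holds wherever both sides are defined in $B(x,d(x))$. As $|v|<d(x)$, the disc $B_x$ lies in a cylinder of height at least $d(x)$. Its multiplicity is at most one plus the modulus of this cylinder.

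(2) Let $x=(\vartheta_0,\ell_0)$, and let $x_i$ be the point at distance $2^{-i}d(x)$ from $p$ on the same ray. A shortest path to $\Sigma$ cannot cross a long cylinder from side to side, because every boundary point is within half a circumference of a zero. So $m_\omega(x_i)\le m_\omega(x)$.

Consecutive discs $B_{x_i}$ overlap in a fixed proportion, and no point of $S$ lies in more than two of them. Choose $n$ with $10L\le n\log2\le11L$. By (1) and \eqref{eq:Poincare},
$$
|\med_{B_x}u-\med_{B_{x_n}}u|^2\le CL\,(1+m_\omega(x))\,D_\omega(u).
$$

By tameness, $\ell_p(\vartheta)\ge\ell_0-L(1+4|\vartheta-\vartheta_0|)$. Let $N$ be the largest integer with $2^N\le\pi k_p$. The cell of $p$ contains the rectangles
$$
Q_j=\{|\vartheta-\vartheta_0|<2^j,\ 5L2^j<\ell_0-\ell<20L2^j\},\qquad0\le j\le N .
$$
They have bounded overlap, and consecutive ones share a fixed proportion. We now apply \eqref{eq:Poincare} three times, with $R\le C'L$.

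First, $B_{x_n}$ occupies a proportion at least $c/L$ of $Q_0$, and on it flat area and $d\vartheta\,d\ell$ are proportional up to a bounded factor. Second, the chain $Q_0,\dots,Q_N$ has length at most $CL$. Third, $\underline\ell_p\ge\ell_0-9L2^N$. So a fixed proportion of $Q_N$, as well as the annulus defining $u[p]$, lies in the cylinder $\{\underline\ell_p-C'k_pL<\ell<\underline\ell_p\}$ and fills a definite part of it. Each of the three steps changes the median by at most $C'L\,D_\omega(u)^{1/2}$.

(3) Say that $x$ \emph{links} two distinct zeros $p$ and $q$ if both are nearest zeros to $x$. Then $\log d(x)\ge\max(\underline\ell_p,\underline\ell_q)$, and by (2),
\begin{equation}\label{eq:link}
|u[p]-u[q]|^2\le CL\,(L+m_\omega(x))\,D_\omega(u).
\end{equation}
For a vertex $S_i$ of $\Gamma_\omega$, let $\Sigma_i$ be the set of zeros whose closed cells meet $S_i$. Since $S_i$ is connected, $\Sigma_i$ is connected by links with $m_\omega(x)=0$.

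If $Z\in\Cal T$ joins $S_i$ and $S_j$, then the closure of $Z$ is covered by the closed cells of $\Sigma_i\cup\Sigma_j$. So these two sets either meet or are linked by a point of that closure. It follows that any two zeros are joined by a sequence $p_0,\dots,p_n$, $n<\sigma$, with links $x_i$ such that $\sum m_\omega(x_i)\le M\sigma\log g$.

Suppose $u[p_0]\le u[p_n]$. Let $s_i=\max_{j\le i}u[p_j]$, and let $u_i$ be the truncation of $u$ to the interval $[s_{i-1},s_i]$. Medians commute with truncation, so $u_i[p_i]-u_i[p_{i-1}]=s_i-s_{i-1}$. Moreover $\sum D_\omega(u_i)\le D_\omega(u)$. Apply \eqref{eq:link} to each $u_i$ and sum, using the Cauchy-Schwarz inequality.
\end{proof}

\begin{proposition}\label{pr:saturation}
For every $\eta\in(0,1)$ there is $C_\eta$ with the following property. Let $\omega$ be tame, let $A$ have area $a\in(0,1/2]$, and put
\begin{equation}\label{eq:parameters}
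r^2=\eta^3a/g,\qquad\tau_*=C_\eta\,a\,\sigma L^2 .
\end{equation}
Then $h_{\tau_*}(x)\ge2\kappa$ for all $x\in A$ with $d(x)>r$ and $m_\omega(x)\le M$.
\end{proposition}

\begin{proof}
Write $\tau=\tau_*$ and $u=u_\tau$. By \eqref{eq:Jbound}, $\sigma L^2D_\omega(u)\le2\tau^2/C_\eta$. We take $C_\eta$ so large that each difference of medians estimated below is at most $\tau/100$, and that $\tau\ge4\kappa$.

Integrating \eqref{eq:EL} over $S$ gives $4\int_{S\setminus A}(1-e^{-u/\kappa})\le a$. Therefore
\begin{equation}\label{eq:superlevel}
|\{u>\tau/4\}|\le3a/2\le3/4 .
\end{equation}

We first find a zero at which the median is small. By \eqref{eq:transport} and \eqref{eq:superlevel}, the points $x'$ such that $u\le\tau/4$ on a proportion at least $1/32$ of $B_{x'}$ fill an area at least $1/32$. By tameness and \eqref{eq:nbhd}, one of them has $m_\omega(x')\le M$ and $d(x')\ge g^{-1/2}/40$. By \eqref{eq:Poincare} and Lemma \ref{lm:medians}(2), its nearest zero $q$ has $u[q]\le0.27\tau$. By Lemma \ref{lm:medians}(3),
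\begin{equation}\label{eq:alllow}
u[p]\le0.28\tau\qquad\text{for all }p\in\Sigma .
\end{equation}

Let $\rho^2=(2+M)a$. By \eqref{eq:superlevel},
\begin{equation}\label{eq:bigdisc}
\begin{gathered}
\med_Bu\le\tau/4\ \text{ for every disc $B$ of radius at least $\rho$}\\
\text{and multiplicity at most $2+M$.}
\end{gathered}
\end{equation}

Now suppose that $x$ is as in the statement and that $h_\tau(x)<2\kappa$. The function $\tau-u$ is non-negative and has Laplacian at most $1$. So its mean on $B=B(x,\min(\rho,d(x)/2))$ is at most $2\kappa+\rho^2\le Ca$, and $\med_Bu\ge0.99\tau$. By \eqref{eq:bigdisc}, $d(x)<2\rho$ and $B=B_x$. Let $p$ be a nearest zero to $x$, and note that $\log(\rho/r)$ is at most a multiple of $L$ depending only on $\eta$.

If $\exp\underline\ell_p<8\rho$, then Lemma \ref{lm:medians}(2) gives $u[p]\ge0.98\tau$, contradicting \eqref{eq:alllow}. Otherwise, move $x$ away from $p$ along its ray, doubling the distance at each step, until the distance lies in $[2\rho,4\rho)$. The corresponding discs lie in the cell of $p$, so they are embedded, and they form a chain of length at most $C\log(\rho/r)$. By \eqref{eq:Poincare}, the median on the last one is at least $0.98\tau$. This contradicts \eqref{eq:bigdisc}.
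\end{proof}

\section{Spectral Gap}\label{spectral}

Let $\mu$ be an ergodic $SL(2,\R)$-invariant probability measure, and let $\delta=1-\lambda_2^\mu\in(0,1]$. Let $\Cal H_\omega\subset L^2(S)$ be the closed subspace of real functions which are harmonic on $S\setminus\Sigma$ for $\omega$.

\subsection{A function which stays almost harmonic}

\begin{lemma}\label{lm:slow}
For every $n$ there is a random pair $(\omega_0,f)$, independent of the angles of the walk, with the following properties. The surface $\omega_0$ has law $\mu$. The function $f\in L^2(S)$ has zero mean, $\|f\|\le1$ and $\E(1-\|f\|^2)\le4\delta$. For $k\le n$,
$$
\E\,\dist(f,\Cal H_{\omega_k})\le C\bigl(\delta^{1/8}+(n\delta)^{1/2}\bigr).
$$
\end{lemma}

\begin{proof}
Choose $\omega$ according to $\mu$, and choose $\zeta$ uniformly on the Hodge unit sphere of $I^\perp$. The function $b(t)=\E\log\|\zeta\|_{g_t\omega}$ is $1$-Lipschitz, and $b(t)/t\to1-\delta$ by Oseledets' theorem. By rotation invariance, $\E\log\|\zeta\|_{G\omega}=b(\log\|G\|)$ for every $G\in SL(2,\R)$.

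Choose $t$ uniformly in $[0,N]$ and put $\omega_0=g_t\omega$. Since $\log\|Gg_t\|-t\to\log|Ge_1|$ as $t\to\infty$, we have
\begin{equation}\label{eq:growth}
\E\log\frac{\|\zeta\|_{G\omega_0}}{\|\zeta\|_{\omega_0}}\longrightarrow(1-\delta)\log|Ge_1|\qquad(N\to\infty),
\end{equation}
uniformly for $G$ in compact sets.

Rescale $\zeta$ so that $\|\zeta\|_{\omega_0}=1$. Let $\xi=(\xi_1,\xi_2)$ be the components of its harmonic representative on $\omega_0$, and set $f=\xi_2$. In the flat coordinates of $G\omega_0$ the same form has components $G^*\xi$, where $G^*$ is the inverse transpose. The harmonic representative $\xi'$ on $G\omega_0$ is the orthogonal projection of $G^*\xi$ onto the harmonic forms. For $G=g_1$ this gives
$$
\log\|\zeta\|_{g_1\omega_0}\le\log\|g_1^*\xi\|\le1-\|\xi_1\|^2/3 .
$$
By \eqref{eq:growth}, $\E\|\xi_1\|^2\le4\delta$ for large $N$.

Now let $G$ be the product of the first $k$ steps of the walk. Put $v=G^*e_2$, so that $|v|=|Ge_1|\le e^k$. Define
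$$
z=\|G\|\,\|\xi_1\|/|v|,\qquad z'=\log\bigl(\|G^*\xi\|/\|\xi'\|\bigr)\ge0 .
$$
Then $\|G^*\xi-fv\|\le z|v|$. The law of $G$ is invariant under right multiplication by rotations (for $k\ge1$). Hence $|v|\ge\|G\|\,|\cos\theta|$ for a uniform angle $\theta$ independent of $\xi$, and $\E\sqrt z\le C\delta^{1/4}$. By \eqref{eq:growth}, for large $N$,
$$
\E z'\le\delta\,\E\log|v|+\E\log(1+z)+\delta\le n\delta+C\delta^{1/4}.
$$

By Pythagoras' theorem, $\|\xi'-G^*\xi\|\le\sqrt{2z'}\,(1+z)|v|$. The function $\xi'\cdot v/|v|^2$ belongs to $\Cal H_{\omega_k}$, so
$$
\dist(f,\Cal H_{\omega_k})\le\min\bigl(1,\,z+(1+z)\sqrt{2z'}\bigr)\le\sqrt z+2\sqrt{2z'}.
$$
Taking expectations finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}
Let $\eta\in(0,1/4)$ be a small absolute constant, to be chosen below. With the parameters \eqref{eq:parameters}, the ratio $\tau_*/r^2=C_\eta\eta^{-3}g\sigma L^2$ does not depend on $A$. Let $\gamma=c\,(r^2/\tau_*)^{3/2}$ be the increment in Proposition \ref{pr:Xi}, and let
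$$
n=\max\bigl(g,\lceil3/\gamma\rceil\bigr).
$$
Once $\eta$ is fixed, $n\le C(g\sigma)^{3/2}(\log g)^3$. So it suffices to derive a contradiction from the assumption $n\delta\le\eta^8$.

Take $(\omega_0,f)$ from Lemma \ref{lm:slow}. The numbers $\epsilon_k=\dist(f,\Cal H_{\omega_k})$ satisfy $\E\epsilon_k\le C\eta$. With probability at least $1-8\delta$ we have $\|f\|^2\ge1/2$. We work on this event; on its complement, $A$ is an arbitrary set of area $1/2$.

Let $\bar f$ be a median of $f$. Then $|\bar f|\le\sqrt2$, and $\|f-\bar f\|\ge\|f\|$ because $f$ has zero mean. After changing the signs of $f$ and $\bar f$ if necessary, the function $\phi=(f-\bar f)_+^2$ has $\int_S\phi\ge1/4$. Choose $s>0$ at random, with density $|\{\phi>s\}|/\int_S\phi$, and put
$$
A=\{\phi>s\}.
$$
Its area $a$ lies in $(0,1/2]$. Define $r$ and $\tau_*$ by \eqref{eq:parameters}.

Fix $k<n$ and work on $\omega_k$. Let $\psi$ be the projection of $f$ onto $\Cal H_{\omega_k}$, and put
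$$
\phi'=(\psi-\bar f)_+^2,\qquad\phi''(x)=\inf_{B(x,\eta d(x))}\phi' .
$$
Then $\int_S|\phi-\phi'|\le C\epsilon_k$. Since $\psi$ is harmonic, its oscillation on $B(x,\eta d(x))$ is at most $C\eta\langle\psi^2\rangle_{B_x}^{1/2}$. By \eqref{eq:transport}, $\int_S(\phi'-\phi'')\le C\eta$.

A point $x\in A$ which is not $r$-interior falls under one of three cases.
\begin{itemize}
\item $\eta d(x)\le r$. By \eqref{eq:nbhd}, these points have area at most $4\pi\eta a$.
\item $\phi''(x)\le s<\phi(x)$.
\item $d(x)>r$, and the set $\{\phi\le s<\phi'\}$ occupies a proportion more than $\eta_0$ of $B(x,r)$. By \eqref{eq:transport}, these points have area at most $\eta_0^{-1}|\{\phi\le s<\phi'\}|$.
\end{itemize}
Divide these areas by $a$ and average over $s$. The mean proportion of points of $A$ which are not $r$-interior is at most
$$
4\pi\eta+4\int_S|\phi-\phi''|+4\eta_0^{-1}\int_S|\phi-\phi'|\le C(\eta+\epsilon_k).
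$$

Call the time $k$ \emph{good} if $\omega_k$ is tame and at least half of $A$ consists of $r$-interior points with $m_{\omega_k}\le M$. We now fix $\eta$ small. By the last estimate, Lemma \ref{lm:cylinders}(2) and Markov's inequality, the expected number of good times $k<n$ is at least $n/2$.

The set $A$ is independent of the angles of the walk. By Propositions \ref{pr:Xi} and \ref{pr:saturation}, $\Xi(\omega_k)$ is a submartingale with values in $[0,1]$, whose conditional increment is at least $\gamma$ at each good time. Hence $n\gamma/2\le1$, contrary to the choice of $n$. \qed

\section{Proofs of main theorems}\label{proofs}

\subsection{An estimate from three return times}
The argument of \cite{AF} requires the excursions of the Teichm\"uller geodesic out of a compact set to have sublinear length. The following estimate, based like \cite{Forni} on Hodge theory, imposes no condition on the excursions.

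\begin{lemma}\label{lm:three}
Let $\Cal C\subset\Omega$ be compact and let $\omega\in\Omega$. There is $K=K(\Cal C,\omega)$ with the following property. Suppose that $0\le s\le t\le t'$ and that $g_s\omega$, $g_t\omega$, $g_{t'}\omega\in\Cal C$. Then, for every non-singular vertical segment $\gamma$ of length $T\ge1$ and every $f\in H^1(S)$ of zero mean,
$$
\frac1T\Bigl|\int_\gamma f\,dy\Bigr|\le K\Bigl(e^{-s}+e^{s-t}\,\Phi_{s,t}(\omega)+e^{t-t'}+\frac{e^{t'}}T\Bigr)\|f\|_{H^1(S)} .
$$
\end{lemma}

\begin{proof}
We may assume $\|f\|^2+D_\omega(f)\le1$. The Poincar\'e inequality holds uniformly on $\Cal C$.

On $g_s\omega$, the form $f\,dy$ has $L^2$ norm at most $e^s$. Write it as the orthogonal sum of a closed form $\beta$ and a coexact form $\beta_1$. Since $d(f\,dy)=Xf\,dx\wedge dy$, the Poincar\'e inequality bounds the norm of $\beta_1$ by $K$. Since $f$ has zero mean, $[\beta]\in I^\perp$.

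On $g_t\omega$, the form $\beta$ has norm at most $e^t$. Write $\beta=dU+\beta_2$, with $\beta_2$ harmonic and $U$ of zero mean. Then $\|U\|\le Ke^t$, and $\beta_2$ has norm at most $e^s\Phi_{s,t}(\omega)$. The vector field $Y$ has length $e^{-s}$ on $g_s\omega$ and $e^{-t}$ on $g_t\omega$. Evaluating the forms on $Y$, we get
$$
f=YU+f_1,\qquad\|f_1\|\le Ke^{-s}+e^{s-t}\Phi_{s,t}(\omega).
$$

Let $10b$ be a lower bound for the lengths of saddle connections on $\Cal C$. On $g_{t'}\omega$, every non-singular vertical segment of length $b$ is a side of an embedded open square without zeros. Indeed, an obstruction on both sides would produce a saddle connection shorter than $10b$. On $\omega$ this square is a rectangle $Q$ of height $l=be^{t'}$ and width $be^{-t'}$.

Let $\chi$ be the tent function of height one on the segment, extended horizontally to $Q$. Comparing the segment with its horizontal translates and integrating by parts, we obtain
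$$
\Bigl|\int\chi f\,dy\Bigr|\le\frac{e^{t'}}b\Bigl|\int_Q\chi f\Bigr|+\int_Q|Xf|
\le\frac{e^{t'}}b\Bigl(\frac2l\|U\|+\|f_1\|\Bigr)+1 .
$$
Place along $\gamma$ at most $2T/l$ such tents, each overlapping the next by half. Their sum equals one, except on two end segments of length at most $l$. By the Sobolev trace inequality \cite[Lemma 9.2]{Forni}, applied to $|f|$, the end segments contribute at most $Ke^{t'}$. Adding up gives the estimate.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta\le1$ be the lower bound of Theorem \ref{gap}. Take $\mu$ from Theorem \ref{th:CE}, and a compact set $\Cal C$ whose interior has measure greater than $3/4$. For almost all $\theta$ and all large $t$, the ray of $r_\theta\omega$ visits $\Cal C$ during $[t,2t]$, and $\Phi_{0,t}(r_\theta\omega)\le e^{(1-\delta/2)t}$.

For large $T=e^R$, choose visits
$$
s\in[\delta R/200,\delta R/100],\qquad t\in[R/16,R/8],\qquad t'\in[R/4,R/2].
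$$
Then
$$
e^{s-t}\Phi_{s,t}\le e^{2s-t}\Phi_{0,t}\le e^{2s-\delta t/2}\le T^{-\delta/100}.
$$
The other three terms in Lemma \ref{lm:three} are at most $T^{-\delta/200}$. Bounded values of $T$ are covered by the trace inequality. So $\theta$ has power saving $\delta/200$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dimension}]
After rotating $\omega$, it is enough to consider $\theta\in[0,\pi/4)$. Let $n_z=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ and $z=\tan\theta\in[0,1)$. The matrices $g_tr_\theta(g_tn_z)^{-1}$, $t\ge0$, are uniformly bounded.

Let $\epsilon<1/3$ and take $V$ from Theorem \ref{th:height}. Let $t_0\ge1$ be large and such that $q=e^{2t_0}$ is an integer. Since $g_{t_0}n_{z/q}=n_zg_{t_0}$, we have for all $\omega'\in\Omega$
$$
\frac1q\sum_{i=0}^{q-1}V(g_{t_0}n_{i/q}\omega')\le b'e^{-(1-\epsilon)t_0}V(\omega')+b'',
$$
where $b'$ does not depend on $t_0$. Put $\chi=e^{-(1-2\epsilon)t_0}$, and fix $t_0$ so that $b'e^{-\epsilon t_0}\le1/2$. The left side is at most $\chi V(\omega')$ outside the compact set $\Cal C_0=\{V\le2b''/\chi\}$. Everywhere it is at most $\chi'V(\omega')$, with $\chi'=1+b''$.

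Expand $z=\sum_{j\ge1}z_jq^{-j}$. Put $\omega_0=\omega$ and $\omega_j=g_{t_0}n_{z_j/q}\omega_{j-1}$. Then $\omega_j$ differs from $g_{jt_0}r_\theta\omega$ by a bounded matrix. So there is a compact set $\Cal C$, independent of $\omega$, such that $\omega_j\in\Cal C_0$ implies $g_{jt_0}r_\theta\omega\in\Cal C$.

Let $N_j=\#\{i<j:\omega_i\in\Cal C_0\}$. For Lebesgue measure the digits $z_j$ are independent and uniform, so
$$
V(\omega_j)\,\chi^{-(j-N_j)}(\chi')^{-N_j}
$$
is a supermartingale. Hence, if $\eta>0$ is small in terms of $\Omega$ and $\epsilon$, the set $\{N_j\le\eta j\}$ has measure at most $V(\omega)e^{-(1-3\epsilon)jt_0}$. It is therefore a union of at most $V(\omega)q^{j(1+3\epsilon)/2}$ intervals of length $q^{-j}$. The points $z$ lying in infinitely many of these sets form a set of Hausdorff dimension at most $(1+3\epsilon)/2$.

Consider any other $z$ and a large $T$. Put $j=\lfloor(\log T)/t_0\rfloor$ and $i=\lfloor\eta j/4\rfloor$. At least $4i$ multiples of $t_0$ in $[0,\log T]$ are times at which the ray visits $\Cal C$. Let $s$, $t$, $t'$ be the visits of rank $i$, $2i$, $3i$. Each of the numbers $s$, $t'-t$ and $\log T-t'$ is at least $i-1$.

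Let $c_1>0$ be the minimum of $1-\Lambda$ on $\bigcup_{0\le v\le1}g_v\Cal C$. By Theorem \ref{th:Forni},
$$
e^{s-t}\Phi_{s,t}(r_\theta\omega)\le e^{-c_1i}.
$$
Lemma \ref{lm:three} shows that $\theta$ has power saving $c_1\eta/(4t_0)$, which depends only on $\Omega$ and $\epsilon$. As $\epsilon$ is arbitrarily small, the first assertion follows, and the second is a consequence of the first.
\end{proof}

\end{document}
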